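\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\bc}{\mathbb C}
\newcommand{\bu}{\mathbf U}
\newcommand{\bxi}{{\boldsymbol\xi}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\se}{\mathsf e}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Fusion products of irreducible modules]{Fusion products of irreducible modules: defining relations and dependence on parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
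We prove that the fusion product of any two finite--dimensional irreducible $\lie{sl}_n$--modules is one of the modules $V(\bxi)$ of Chari and Venkatesh. This establishes in type $A$ the presentation conjectured by E.~Feigin, determines the local Weyl modules of $\lie{sl}_n\otimes\bc[t]/(t^2)$, and lifts the Lam--Postnikov--Pylyavskyy inequality to a surjection of graded modules. We then show that the presentation fails for three factors. Finally, we disprove the conjecture of B.~Feigin and Loktev that fusion products are independent of the evaluation parameters: for $\lie{sl}_4$ even the graded character depends on them.
\end{abstract}
\maketitle

\section*{Introduction}

Let $\lie g$ be a complex simple Lie algebra and $\lie g[t]=\lie g\otimes\bc[t]$ its current algebra. A tensor product of irreducible $\lie g$--modules, evaluated at distinct points of $\bc$, is a cyclic $\lie g[t]$--module, and so it is filtered by the degree in $t$. The associated graded module is the fusion product of \cite{FL}. It gives a graded version of tensor product multiplicities, but the definition reveals little about its structure.

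Chari and Venkatesh \cite{CV} defined modules $V(\bxi)$ by generators and relations, starting from one partition $\xi^\alpha$ for each positive root $\alpha$. They simplified the relations for rectangles and special fat hooks, and they found the $\lie g$--stable Demazure modules among the resulting modules. For $\lie{sl}_2$ they proved \cite[Theorem 5]{CV} (see also \cite{FF}) that
\begin{equation}\label{star}\tag{$*$}
V(\lambda^1)*\cdots*V(\lambda^k)\cong V(\bxi),\qquad \xi^\alpha\ \text{the partition with parts}\ \lambda^1(h_\alpha),\dots,\lambda^k(h_\alpha).
\end{equation}
We study how far \eqref{star} extends to higher rank. Two conjectures are involved.

The first is due to E.~Feigin (see \cite{Fo} and \cite[Conjecture 2.3]{FFLe}), and it amounts to \eqref{star} for $k=2$. In type $A$ it was known when one weight is very large compared with the other \cite{FFL}, and for special weights such as multiples of fundamental weights \cite{Fo,N1,N2}. Barth and Kus \cite{BaK} proved it in rank two, with a restriction in type $G_2$. Theorem \ref{two} proves it for $\lie{sl}_n$, for all $n$ and all pairs of weights. A consequence is the case $t^2=0$ of the conjecture on truncated Weyl modules in type $A$, for which partial results are in \cite{KL}. Another is the Schur positivity conjecture of Lam, Postnikov and Pylyavskyy (see \cite{CFS}). This was recently proved combinatorially by Speyer \cite{Sp}; here it is obtained degree by degree, from a canonical surjection.

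The second conjecture, made in \cite{FL}, says that fusion products do not depend on the chosen points and are associative. Independence is known for Kirillov--Reshetikhin modules \cite{AK,DK,N2} and for various Demazure modules \cite{CV,V}, and the general case is listed as open in \cite{KM}. Theorem \ref{dep} disproves the conjecture, for irreducible modules with their highest weight vectors, whenever the Dynkin diagram contains $A_3$. Theorem \ref{dfour} gives a counterexample for $\lie{so}_8$ with only four factors. We also show that \eqref{star} already fails for three $\lie{sl}_3$--modules. Thus for $n\ge3$ the isomorphism \eqref{star} holds for all tuples of nonzero weights of $\lie{sl}_n$ precisely when $k\le2$. We do not settle Feigin's conjecture outside type $A$, nor the dependence on parameters for exactly three factors.

The proof of Theorem \ref{two} uses skew Howe duality to pass to functions on square--zero matrices. Howe duality has been applied to Weyl modules in \cite{FKM,CHNT}. The ring of functions on square--zero matrices was studied by Strickland \cite{St}. The idea of degenerating an orbit closure in a spherical variety to a union of Schubert varieties is Brion's \cite{B}, and our use of Frobenius splitting follows Ramanathan \cite{R}. The counterexamples use generating functions in the manner of \cite{FS}, and the first was suggested by the monomial bases of \cite{FFL}.

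Section 1 fixes notation and states the results we quote. Section 2 states the theorem on two factors and its consequences. In Section 3 we translate it into a statement about square--zero matrices. Section 4 treats the relations among minors, and Section 5 completes the proof. Section 6, which is independent of Sections 2--5, contains the counterexamples.

\section{Preliminaries}

\subsection{}
We use the notation of \cite{CV}. Thus $R^+$ is the set of positive roots, $P^+$ the set of dominant weights, and $\alpha_i$, $\omega_i$ are the simple roots and fundamental weights. The elements $x_\alpha^\pm,h_\alpha$ form an $\lie{sl}_2$--triple, $x_i^\pm=x^\pm_{\alpha_i}$, $h_i=h_{\alpha_i}$, and $\lie g=\lie n^-\oplus\lie h\oplus\lie n^+$. The irreducible module $V(\lambda)$ has highest weight vector $v_\lambda$. We write $xt^s$ for $x\otimes t^s$. For a $\lie g$--module $V$ and $z\in\bc$, we let $V^z$ be the $\lie g[t]$--module on which $xt^s$ acts as $z^sx$. Intervals such as $[a,b]$ and $(a,b]$ consist of integers.

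\subsection{}\label{fusion}
For distinct $z_1,\dots,z_k$, the module $V(\lambda^1)^{z_1}\otimes\cdots\otimes V(\lambda^k)^{z_k}$ is generated by the product $v$ of the highest weight vectors \cite{FL}. Set
$$F^d=\bu(\lie g[t])_{\le d}\,v=\bu(\lie n^-[t])_{\le d}\,v .$$
The fusion product is $\bigoplus_dF^d/F^{d-1}$, and $\bar v$ denotes its generator. An affine change of the variable $t$ does not affect its isomorphism class, so for $k=2$ the parameters play no role. The top weight space is a line, and hence the annihilator of $\bar v$ is an invariant of the isomorphism class.

\subsection{}\label{weyl}
The local Weyl module $W_\loc(\lambda)$ is generated by $w_\lambda$ with the relations
$$\lie n^+[t]w_\lambda=0,\qquad (ht^s)w_\lambda=\delta_{s,0}\lambda(h)w_\lambda\quad(h\in\lie h),\qquad (x_i^-)^{\lambda(h_i)+1}w_\lambda=0.$$
It is finite--dimensional. For $\lie{sl}_n$ and $\lambda=\omega_{i_1}+\cdots+\omega_{i_m}$, Chari and Loktev \cite{CL} proved that
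\begin{equation}\label{cl}
W_\loc(\lambda)\cong V(\omega_{i_1})^{z_1}*\cdots*V(\omega_{i_m})^{z_m}.
\end{equation}
Given partitions $\xi^\alpha$ of $\lambda(h_\alpha)$, the module $V(\bxi)$ is the quotient of $W_\loc(\lambda)$ by the relations
$$(x_\alpha^+t)^s(x_\alpha^-)^{s+r}v_\bxi=0,\qquad r,s\ge1,\quad s+r\ge1+rk+\textstyle\sum_{j>k}\xi^\alpha_j\ \text{ for some }k\ge1,$$
where $v_\bxi$ is the image of $w_\lambda$. If every $\xi^\alpha$ has at most two parts, then by \cite[Theorem 1 and Proposition 2.7]{CV} these relations are equivalent to
\begin{equation}\label{rel}
(x^-_\alpha t^2)v_\bxi=0,\qquad (x^-_\alpha t)^{\xi_2^\alpha+1}v_\bxi=0,\qquad\alpha\in R^+.
\end{equation}
In that case the ideal $t^2\lie g[t]$ acts by zero.

\subsection{}\label{split}
Let $\cB_1,\cB_2,\cB_3$ be partial flag varieties of $GL_m$, possibly points, and let $\mathcal L$ be an ample line bundle on their product. Consider the sets $Z\times\cB_3$ and $\cB_1\times Z'$, where $Z$ and $Z'$ are closed and stable under the diagonal action. Call a subset \emph{good} if it is obtained from these by finite unions and intersections. Let $I(C)$ be the space of sections of $\mathcal L$ vanishing on $C$.

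\begin{lem}
If $C$ and $C'$ are good, then every section of $\mathcal L$ on $C$ extends to the product, and $I(C\cap C')=I(C)+I(C')$.
\end{lem}

\begin{proof}
In positive characteristic, the cube of the full flag variety has a Frobenius splitting compatible with each set of triples in which the relative positions of the first and second flags, and of the second and third flags, are bounded by given Weyl group elements \cite[Theorem 2.3.10]{BK}. It descends to a splitting of $\cB_1\times\cB_2\times\cB_3$ compatible with all good sets. Hence the scheme--theoretic intersections of good sets are reduced, and $H^1(\mathcal I_C\otimes\mathcal L)=0$ for good $C$ \cite[\S1.2]{BK}. Both facts pass to characteristic zero \cite[\S1.6]{BK}. Now use the exact sequence $0\to\mathcal I_{C\cup C'}\to\mathcal I_C\oplus\mathcal I_{C'}\to\mathcal I_{C\cap C'}\to0$.
\end{proof}

\section{The fusion product of two irreducible modules}

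In Sections 2--5 we take $\lie g=\lie{sl}_n$. We fix $\lambda^\pm\in P^+$ with $\lambda=\lambda^++\lambda^-\neq0$, and we let $\xi^\alpha$ be the partition with parts $\lambda^+(h_\alpha)$ and $\lambda^-(h_\alpha)$.

\subsection{}
Our first main result is the following.

\begin{thm}\label{two}
There is an isomorphism of graded $\lie g[t]$--modules $V(\lambda^+)*V(\lambda^-)\cong V(\bxi)$. Equivalently, the fusion product is the quotient of $W_\loc(\lambda)$ by the relations
$$(x_\alpha^-t^2)w_\lambda=0,\qquad (x_\alpha^-t)^{\min\{\lambda^+(h_\alpha),\,\lambda^-(h_\alpha)\}+1}w_\lambda=0,\qquad\alpha\in R^+.$$
\end{thm}

\begin{cor}
\textup{(i)} Suppose that $\mu^\pm\in P^+$, that $\mu^++\mu^-=\lambda$, and that $\min_\pm\mu^\pm(h_\alpha)\le\min_\pm\lambda^\pm(h_\alpha)$ for all $\alpha\in R^+$. Then there is a surjection of graded $\lie g[t]$--modules
$$V(\lambda^+)*V(\lambda^-)\to V(\mu^+)*V(\mu^-).$$

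\textup{(ii)} Write $\lambda=\omega_{i_1}+\omega_{i_2}+\cdots$ with $i_1\le i_2\le\cdots$. Then
$$W_\loc(\lambda)/t^2\lie g[t]W_\loc(\lambda)\cong V(\omega_{i_1}+\omega_{i_3}+\cdots)*V(\omega_{i_2}+\omega_{i_4}+\cdots).$$
\end{cor}

\begin{proof}
Part (i) is immediate from the presentation. In (ii), the minimum attached to $\alpha$ is $\lfloor\lambda(h_\alpha)/2\rfloor$. In the left hand side, $(x_\alpha^-t)^sw_\lambda$ is killed by $x_\alpha^+$ and has $h_\alpha$--weight $\lambda(h_\alpha)-2s$. It therefore vanishes if $2s>\lambda(h_\alpha)$.
\end{proof}

\subsection{}\label{easy}
Let $z_\pm$ be the parameters. The element $x_\alpha^-\otimes(t-z_\mp)$ acts only on the factor $V(\lambda^\pm)$, so its power $\lambda^\pm(h_\alpha)+1$ kills $v$. Also $\lie g\otimes(t-z_+)(t-z_-)$ acts by zero. Taking leading terms gives a surjection $V(\bxi)\to V(\lambda^+)*V(\lambda^-)$. It remains to prove that
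\begin{equation}\label{goal}
\dim V(\bxi)\le\dim V(\lambda^+)\dim V(\lambda^-).
\end{equation}

Regard $\lambda$ as a partition $m=\lambda_1\ge\cdots\ge\lambda_n=0$, and let $\gamma=\lambda'$ be its transpose. Then $1\le\gamma_j\le n-1$ for all \emph{columns} $j\in[1,m]$. The columns of length $i$ form the \emph{block} $C_i=(\lambda_{i+1},\lambda_i]$. Give $\lambda^+(h_i)$ of them the colour $+$, and the other $\lambda^-(h_i)$ the colour $-$. Let $n^\pm(a,b)$ be the number of columns of colour $\pm$ in $(a,b]$, and put
$$r_{dc}=\min_\pm n^\pm(\lambda_c,\lambda_d),\qquad1\le d\le c\le n.$$
If $d<c$ and $x_\alpha^-$ is the matrix unit $E_{cd}$, then $r_{dc}=\xi_2^\alpha$. We extend $V(\bxi)$, $W_\loc(\lambda)$ and the fusion products to $\lie{gl}_n[t]$ by letting $\mathrm{Id}\otimes t^s$ act as $\delta_{s,0}|\lambda|$.

\subsection{}\label{perm}
For $x,\phi\in\bc^n$ write $x\phi=\sum x_a\phi_bE_{ab}$. For $\mathbf p,\mathbf q\in\mathbb Z_{\ge0}^n$, each with sum $k$, let $y_{\mathbf p,\mathbf q}\in\bu(\lie{gl}_n[t])$ be the coefficient of $x^{\mathbf p}\phi^{\mathbf q}$ in $(x\phi\,t)^k$.

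\begin{lem}
We have $y_{\mathbf p,\mathbf q}v_\bxi=0$ if
\begin{equation}\label{viol}
\sum_{a\le c}p_a+\sum_{a\ge d}q_a>k+r_{dc}\quad\text{for some }d\le c.
\end{equation}
\end{lem}

\begin{proof}
The elements of $\lie{gl}_n\otimes t$ commute on $V(\bxi)$, and the upper triangular ones kill $v_\bxi$. Let $x'$ be the part of $x$ supported in $[1,c]$, and $\phi'$ the part of $\phi$ supported in $[d,n]$. We claim that $(x'\phi'\,t)^{r_{dc}+1}v_\bxi=0$.

If $c=d$, then $x'\phi'$ is upper triangular and the claim is clear. If $c>d$, we may assume by density that $x_c\phi_d\ne0$. Changing $x_d$ alters $x'\phi'$ by an upper triangular matrix, so we may also assume that $\sum x'_a\phi'_a=0$. Then $x'\phi'$ is conjugate to $E_{cd}$ under the upper triangular subgroup of $GL_n$. This subgroup preserves the line $\bc v_\bxi$, so the claim follows from \eqref{rel}.

The difference $x\phi-x'\phi'$ has degree at most one in $(x',\phi')$. By the claim, $(x\phi\,t)^kv_\bxi$ therefore has degree at most $k+r_{dc}$ in these variables.
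\end{proof}

\section{The connection with square--zero matrices}

\subsection{}\label{howe}
Let $U=\bc^m$ have basis $u_1,\dots,u_m$ and matrix units $\se_{ij}$. Put $U_b=\langle u_1,\dots,u_b\rangle$ and $K=GL(U)$. Let $Q\subset K$ be the stabilizer of the subspaces $U_{\lambda_1},\dots,U_{\lambda_n}$. Then $\gamma$ is a character of $Q$, and the corresponding line bundle on $K/Q$ is ample. We write $L(\chi)$ for the irreducible $K$--module of highest weight $\chi$.

Let $\Lambda=\bigwedge(\bc^n\otimes U)$. Skew Howe duality \cite{H} states that
$$\Lambda=\bigoplus_\nu V(\nu)\otimes L(\nu'),$$
where $\nu$ runs over the partitions in an $n\times m$ box. The joint highest weight vector of the summand is $\mathsf v_\nu=\bigwedge_{j\le\nu_a}e_a\otimes u_j$, and it spans its joint weight space. Put $\mathsf v=\mathsf v_\lambda$.

Let $\psi_{aj}$ be exterior multiplication by $e_a\otimes u_j$, and $\psi^*_{aj}$ the corresponding contraction. For $X\in\End U$ set $E_{ab}(X)=\sum X_{ij}\psi_{ai}\psi^*_{bj}$. Then $E_{ab}t^s\mapsto E_{ab}(X^s)$ is an action of $\lie{gl}_n[t]$ on $\Lambda$. For $y\in\bu(\lie{gl}_n[t])$, let $f_y(X)$ be the result of applying $y$ to $\mathsf v$ in this action. It is a polynomial function of $X$, and
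\begin{equation}\label{equiv}
g\,f_y(g^{-1}Xg)=\gamma(g)f_y(X),\qquad g\in Q.
\end{equation}
If $X$ is diagonal with distinct entries, then $\mathsf v$ generates the tensor product of the $V(\omega_{\gamma_j})^{X_{jj}}$. Let $X_0$ be the diagonal matrix with entry $z_\pm$ in the columns of colour $\pm$. For $X=X_0$, the vector $\mathsf v$ generates $V(\lambda^+)^{z_+}\otimes V(\lambda^-)^{z_-}$.

\subsection{}\label{ring}
Let $A$ be the quotient of $\bc[\End U]$ by the ideal generated by $\tr X$ and the entries of $X^2$. Let $\Delta_{IJ}$ be the minor with rows $I$ and columns $J$. For a partition $\mu$ with $\ell\le m/2$ parts, put
$$\tilde\mu=(\mu_1,\dots,\mu_\ell,0,\dots,0,-\mu_\ell,\dots,-\mu_1).$$
Let $\cB_\mu$ be the closed $K$--orbit in $\mathbb P(L(\tilde\mu))$, so that $L(\tilde\mu)^*=H^0(\cB_\mu,\mathcal O(1))$. We abbreviate the partition $(1^k)$ to $[k]$.

A \emph{matching} of length $\ell$ is a sequence of pairs $(i_l,j_l)_{l\le\ell}$ formed from $2\ell$ distinct columns. We write $I_k=\{i_1,\dots,i_k\}$ and $J_k=\{j_1,\dots,j_k\}$. A matching defines a torus--fixed point of $\cB_\mu$, and every fixed point arises in this way. It is the flag of subspaces
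$$\langle u_i:i\in I_k\rangle\subset\langle u_j:j\notin J_k\rangle,\qquad k\ \text{a column length of}\ \mu.$$

\begin{lem}
\textup{(i)} We have $A=\bigoplus_\mu A_\mu$, where $A_\mu\cong L(\tilde\mu)^*$ lies in degree $|\mu|$. The space $A_{[k]}$ is spanned by the minors of size $k$.

\textup{(ii)} For any matching of length $\ell$, the product $\prod_k\Delta_{I_kJ_k}^{\mu_k-\mu_{k+1}}$ is an extremal weight vector of $A_\mu$. Its value at $\sum a_l\se_{i_lj_l}$ is $\pm\prod a_l^{\mu_l}$.

\textup{(iii)} The product $A_\mu A_\kappa$ lies in the sum of the $A_\rho$ with $\rho\le\mu+\kappa$ in the dominance order. Its component in $A_{\mu+\kappa}$ is given by multiplication of sections, up to a nonzero scalar.
\end{lem}

\begin{proof}
The dual of the degree $d$ part of $A$ consists of those tensors in $S^d(U\otimes U^*)$ all of whose contractions vanish. By \cite{Ko}, the traceless part of $S_\mu U\otimes S_\kappa U^*$ is irreducible of highest weight $(\mu_1,\mu_2,\dots,-\kappa_2,-\kappa_1)$ if $\mu$ and $\kappa$ have at most $m$ parts in total, and is zero otherwise. The Cauchy formula now gives (i).

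The value in (ii) is clear. If $i_l=l$ and $j_l=m+1-l$, the product is a lowest weight vector of weight $-\tilde\mu$, and the other cases follow by permuting the columns. Part (iii) follows by comparing weights, since by (ii) the product of the lowest weight vectors is nonzero.
\end{proof}

\subsection{}
Set $\cA=L(\gamma)^*\otimes A=\bigoplus_\mu\cA_\mu$, where $\cA_\mu=L(\gamma)^*\otimes A_\mu$ is the space of sections of an ample line bundle on $K/Q\times\cB_\mu$. Let $D\subset A$ be a $Q$--submodule. Define $\Gamma(D)$ to be the largest $K$--submodule of $\cA$ whose elements take values in $D$ at the base point of $K/Q$, and put
$$\cM(D)=\{f\in D\otimes\Lambda:\ gf=\gamma(g)f\ \text{ for }g\in Q\}.$$
For a $K$--module $N$ let $\Phi(N)=(N\otimes\Lambda)^K$. The functor $\Phi$ is exact, and Frobenius reciprocity gives $\Phi\Gamma(D)=\cM(D)$. The space $\cM(A)=\Phi(\cA)$ is a $\lie{gl}_n[t]$--module, and by \eqref{equiv} it contains the classes of the $f_y$.

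\subsection{}\label{onto}
We can now relate $\cM(A)$ to $V(\bxi)$.

\begin{prop}
\textup{(i)} Every element of $\cM(A)$ has the form $f_y$, and $\varphi(f_y)=yv_\bxi$ is a well--defined surjection $\varphi:\cM(A)\to V(\bxi)$.

\textup{(ii)} Let $N\subset\cA$ be a finite--dimensional $K$--submodule such that every constituent of $N^*$ occurs in $\Lambda$. If $\varphi$ kills $\Phi(N)$, then it kills $\Phi(AN)$.
\end{prop}

\begin{proof}
The algebra $\End\Lambda$ is the Clifford algebra on $n$ copies of $U\oplus U^*$. Hence, by the first fundamental theorem of invariant theory, every $K$--equivariant polynomial map from tuples of matrices to $\End\Lambda$ is a linear combination of products of the maps $\tr(w)$ and $E_{ab}(w)$, where $w$ is a word in the matrices. In particular, $\bu(\lie{gl}_n[t])$ maps onto $\Hom_K(\Lambda,A\otimes\Lambda)$.

Under the hypothesis of (ii), any $K$--map $N^*\to A\otimes\Lambda$ is a sum of composites $N^*\to\Lambda\to A\otimes\Lambda$. Thus $\Phi(AN)$ is generated by $\Phi(N)$ over $\lie{gl}_n[t]$. Taking $N=L(\gamma)^*$ proves the first assertion of (i), and (ii) will follow once $\varphi$ is well defined.

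Suppose that $y$ is homogeneous of degree $d$ and that $f_y=0$ in $A\otimes\Lambda$. By complete reducibility,
$$f_y(X)=\big(\tr(X)\,e(X)+e'(X,X^2)\big)\mathsf v,$$
where $e$ and $e'$ are equivariant maps to $\End\Lambda$, and $e'$ is linear in its second argument. By the first paragraph, $f_y-f_{y'}$ is a sum of terms $c(X)f_{y''}(X)$. Here $y'$ has degree $d$ and lies in the ideal generated by $t^2\lie{gl}_n[t]$, each $c$ is a scalar function, and each $y''$ has degree less than $d$. Evaluate at a diagonal $X$ with distinct entries. This gives $(y-y')\mathsf v\in F^{d-1}$, so $(y-y')w_\lambda=0$ by \eqref{cl}. Since $y'$ acts by zero on $V(\bxi)$, we obtain $yv_\bxi=0$.
\end{proof}

\subsection{}\label{cone}
Call a matching \emph{coloured} if, for every $l$, we have $i_l<j_l$ and these two columns have opposite colours. Let $Y$ be the set of $Q$--conjugates of the matrices $\sum a_l\se_{i_lj_l}$, for all coloured matchings and all $a_l\in\bc$. Let $I_Y\subset A$ be the ideal of $Y$.

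\begin{lem}
We have $\dim\cM(A)/\cM(I_Y)\le\dim V(\lambda^+)\dim V(\lambda^-)$.
\end{lem}

\begin{proof}
Suppose that $y$ is homogeneous of degree $d$ and kills the generator of the fusion product. Then $f_{y+y'}(X_0)=0$ for some $y'$ of smaller degree, and so $f_{y+y'}$ vanishes on the $Q$--orbit of $X_0$. For $X=\sum a_l\se_{i_lj_l}$ as above and $s\in\bc$, the matrix $X_0+sX$ lies in this orbit, because $z_+\neq z_-$. The coefficient of $s^d$ gives $f_y(X)=0$. By \eqref{equiv} we get $f_y\in\cM(I_Y)$. Hence $\cM(A)/\cM(I_Y)$ is a quotient of the fusion product.
\end{proof}

\section{The relations among minors}

\subsection{}\label{minors}
For sets of columns $I,J$ and for $d\le c$, put
$$\epsilon_{dc}(I,J)=|J\cap[1,\lambda_d]|-|I\cap[1,\lambda_c]|.$$
A pair of disjoint $k$--element sets $(I,J)$ is \emph{admissible} if $\epsilon_{dc}(I,J)\le r_{dc}$ for all $1\le d\le c\le n$. For $1\le k\le m/2$, let $S_k\subset\cB_{[k]}$ be the set of flags $U'\subset U''$ such that
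$$\lambda_d-\dim(U''\cap U_{\lambda_d})-\dim(U'\cap U_{\lambda_c})\le r_{dc}\quad\text{for all }d\le c.$$
This set is closed and $Q$--stable, and its torus--fixed points are the admissible pairs. Let $D_k\subset A_{[k]}$ be the space of sections vanishing on $S_k$.

\begin{prop}
The map $\varphi$ kills $\cM(D_k)$.
\end{prop}

We prove this in the remaining subsections by showing that $\cM(D_k)$ lies in the $\lie{gl}_n$--module generated by the relations of Lemma \ref{perm}. The symbol $\doteq$ denotes equality up to a nonzero scalar.

\subsection{}
Let $\zeta_j$ and $\eta_j$ be Grassmann variables spanning $U^*$ and $U$ respectively. The map $\Theta:\zeta_I\eta_J\mapsto\Delta_{IJ}$ is a $K$--equivariant surjection from the elements of bidegree $(k,k)$ onto $A_{[k]}$. It kills the multiples of $\sum_j\zeta_j\eta_j$, because $A_{[k]}^*$ consists of traceless tensors.

Let these variables anticommute with the $\psi_{aj}$ and $\psi^*_{aj}$. Put $\psi_a=\sum_j\zeta_j\psi_{aj}$ and $\psi_a^*=\sum_j\eta_j\psi^*_{aj}$. In the operator $(\sum x_a\phi_bE_{ab}(X))^k$, move all the $\psi^*_{bj}$ to the right. Each anticommutator produces an entry of $X^2$ and so contributes zero. The remaining products of entries of $X$ assemble into minors, and we obtain
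\begin{equation}\label{fy}
f_{y_{\mathbf p,\mathbf q}}\doteq\Theta\Big(\prod_a\psi_a^{p_a}(\psi_a^*)^{q_a}\,\mathsf v\Big)\in\cM(A_{[k]}).
\end{equation}
Let $\cM'$ be the $\lie{gl}_n$--submodule generated by those elements \eqref{fy} which satisfy \eqref{viol}. By Lemma \ref{perm}, $\varphi(\cM')=0$.

\subsection{}\label{symbol}
For $f\in\cM(A_{[k]})$, let $\sigma_\nu(f)\in A_{[k]}$ be the coefficient of $\mathsf v_\nu$ in $f$. We have
$$\cM(A_{[k]})=\bigoplus_\nu V(\nu)\otimes\Hom_Q\big(L(\nu')^*\otimes\bc_\gamma,\,A_{[k]}\big).$$
The map $\sigma_\nu$ kills all summands but the $\nu$--th. On that one it takes the highest weight coordinate in $V(\nu)$ and evaluates the homomorphism on the lowest weight vector of $L(\nu')^*$. This vector generates $L(\nu')^*$ over $Q$, so the evaluation is injective. It therefore suffices to prove that
\begin{equation}\label{incl}
\sigma_\nu(\cM(D_k))\subset\sigma_\nu(\cM')\quad\text{for all }\nu.
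\end{equation}

Each $\sigma_\nu(f)$ has weight $\gamma-\nu'$ and is a lowest weight vector for the Levi subgroup of $Q$. We may thus assume that $\nu'$ arises from $\gamma$ by adding $1$ on a set $I_0$ and subtracting $1$ on a disjoint set $J_0$, with $|I_0|=|J_0|=k-s$ and $s\ge0$. Call the other columns \emph{free}, and let $\ell_i$ be the number of free columns in $C_i$. They are consecutive, since $\nu'$ is a partition. Put
$$\pi_i=\sum_{j\in C_i}\zeta_j\eta_j,\qquad w_a=\sum_{i\ge a}\pi_i=\sum_{j\le\lambda_a}\zeta_j\eta_j .$$

Lift $\sigma_\nu(f)$ through $\Theta$ to a lowest weight vector for the Levi subgroup. The lift is $\zeta_{I_0}\eta_{J_0}$ times a polynomial in the $\zeta_j\eta_j$ with $j$ free. For the general linear group of the free columns of a block, it is a lowest weight vector of weight zero, and hence is invariant. Therefore
\begin{equation}\label{gform}
\sigma_\nu(f)=\Theta\big(\zeta_{I_0}\eta_{J_0}\,g(\pi_1,\dots,\pi_{n-1})\big),
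\end{equation}
with $g$ homogeneous of degree $s$. The right hand side is zero if $g$ lies in the ideal generated by $w_1$ and the $\pi_i^{\ell_i+1}$.

\subsection{}\label{rows}
Let $s_1,\dots,s_n\ge0$ have sum $s$, and put
$$p_a=\max(\nu_a-\lambda_a,0)+s_a,\qquad q_a=\max(\lambda_a-\nu_a,0)+s_a.$$
The coefficient of $\mathsf v_\nu$ in \eqref{fy} is a product over the rows $a$. To turn the row $[1,\lambda_a]$ into $[1,\nu_a]$, one must add $(\lambda_a,\nu_a]$ or remove $(\nu_a,\lambda_a]$, and then remove and restore any $s_a$ of the common entries. So row $a$ contributes a nonzero multiple of $\zeta_{(\lambda_a,\nu_a]}\eta_{(\nu_a,\lambda_a]}w_a^{s_a}$, and
$$\sigma_\nu(f_{y_{\mathbf p,\mathbf q}})\doteq\Theta\Big(\zeta_{I_0}\eta_{J_0}\prod_aw_a^{s_a}\Big).$$
The boxes added in rows $a\le c$ lie in the columns $I_0\cap(\lambda_c,m]$. The boxes removed in rows $a\ge d$ lie in the columns $J_0\cap[1,\lambda_d]$. Hence \eqref{viol} becomes
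\begin{equation}\label{viol2}
s_d+\cdots+s_c>r_{dc}-\epsilon_{dc}(I_0,J_0)\quad\text{for some }d\le c.
\end{equation}

\subsection{}\label{cups}
Let $\pi_i$ act on $\bc[\tau_1,\dots,\tau_{n-1}]$ as $\partial/\partial\tau_i$. Let $H$ be the space of forms of degree $s$ which are killed by $w_1$ and have degree at most $\ell_i$ in $\tau_i$. These forms are polynomials in the differences $\delta_a=\tau_a-\tau_{a-1}$, $2\le a\le n-1$, and $w_a$ acts on them as $\partial/\partial\delta_a$. Write $\deg_{dc}$ for the total degree in those $\delta_a$ with $a\in[d,c]$.

Arrange groups of $\ell_1,\dots,\ell_{n-1}$ points on a line. A \emph{cup diagram} $\mathsf c$ is a set of $s$ noncrossing arcs with distinct endpoints, such that no arc joins two points of one group and no unused point lies under an arc. Let $h_{\mathsf c}\in H$ be the product, over its arcs, of $\tau_{i'}-\tau_i=\delta_{i+1}+\cdots+\delta_{i'}$, where $i<i'$ are the groups joined by the arc.

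\begin{lem}
The $h_{\mathsf c}$ form a basis of $H$. For all $d\le c$, the degree $\deg_{dc}$ of a linear combination is the maximum of $\deg_{dc}h_{\mathsf c}$ over the terms that occur.
\end{lem}

\begin{proof}
The space $H$ consists of the highest weight vectors of weight $\sum\ell_i-2s$ in the tensor product of the irreducible $\lie{sl}_2$--modules of dimensions $\ell_i+1$. By the Clebsch--Gordan rule, its dimension is the number of cup diagrams.

The case $n=2$ is trivial, and otherwise we may assume that $2\le d\le c\le n-1$. Order monomials first by $\deg_{dc}$, and then lexicographically with
$$\delta_d>\cdots>\delta_{n-1}>\delta_{d-1}>\cdots>\delta_2.$$
The leading variable of an arc $(i,i')$ is $\delta_d$ if $i<d\le i'$, it is $\delta_{i+1}$ if $i\ge d$, and it is $\delta_{i'}$ if $i'<d$. So the leading monomial of $h_{\mathsf c}$ records the number of arcs passing between groups $d-1$ and $d$, the number of left ends in each group $i\ge d$, and the number of right ends in each group $i'<d$.

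These numbers determine $\mathsf c$. Indeed, move to the right from group $d$. In each group the left ends are the last points, and the other points must close the open arcs, innermost first, as long as there are any. The argument to the left is symmetric. The leading monomials are thus distinct, and both assertions follow.
\end{proof}

\subsection{}
\emph{Proof of Proposition \ref{minors}.} Let $H'\subset H$ be defined by the inequalities $\deg_{dc}h\le r_{dc}-\epsilon_{dc}(I_0,J_0)$ for all $d\le c$. By Lemma \ref{cups}, $H'$ is spanned by the $h_{\mathsf c}$ which it contains. Fix such a $\mathsf c$, and identify the points of group $i$ with the free columns of $C_i$.

An arc $(i,i')$ gives columns $j\in C_{i'}$ and $j'\in C_i$, with $j<j'$. Let $I$ be the union of $I_0$ and all the $j'$, and $J$ the union of $J_0$ and all the $j$. The arc contributes $1$ to $\epsilon_{dc}(I,J)$ if $i'\ge d$ and $i<c$, and contributes $0$ otherwise. Hence $\epsilon_{dc}(I,J)=\epsilon_{dc}(I_0,J_0)+\deg_{dc}h_{\mathsf c}$, and $(I,J)$ is admissible.

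Consequently $D_k$ annihilates the $Q$--submodule generated by the vector $u_I\otimes u_J^*$ of $A_{[k]}^*\subset\bigwedge^kU\otimes\bigwedge^kU^*$. Applying $\prod\se_{jj'}$, with the product taken over the arcs, we see that this submodule contains
$$u_{I_0}u^*_{J_0}\prod\big(u_ju_j^*-u_{j'}u_{j'}^*\big).$$
The pairing of this vector with \eqref{gform} is a nonzero multiple of $g(\partial)h_{\mathsf c}$. So if $f\in\cM(D_k)$, then $g(\partial)$ kills $H'$.

Now $H'$ is the common kernel, in degree $s$, of $w_1$, of the $\pi_i^{\ell_i+1}$, and of the monomials $\prod w_a^{s_a}$ of degree $s$ satisfying \eqref{viol2}. By duality, $g$ is a linear combination of these monomials modulo the ideal generated by $w_1$ and the $\pi_i^{\ell_i+1}$. By Section \ref{rows} this proves \eqref{incl}. \qed

\section{Schubert varieties and the proof of Theorem \ref{two}}

\subsection{}\label{upper}
Let $S_\mu\subset\cB_\mu$ be the intersection of the preimages of the $S_k$, where $k$ runs over the column lengths of $\mu$. Let $N_\mu\subset\cA_\mu$ be the space of sections vanishing on
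$$\cS_\mu=K\cdot(\{Q\}\times S_\mu)\subset K/Q\times\cB_\mu.$$
In particular $N_{[k]}=\Gamma(D_k)$. Put $\mathcal J=\sum_{k\geq1}A\,N_{[k]}$. Order the partitions of each size lexicographically, and filter each graded piece of $\cA$ accordingly.

\begin{prop}
The map $\varphi$ kills $\Phi(\mathcal J)$, and $\operatorname{gr}\mathcal J$ contains $\bigoplus_\mu N_\mu$.
\end{prop}

\begin{proof}
The highest weight of any constituent of $L(\gamma)\otimes A_{[k]}^*$ differs from $\gamma$ by at most one in each entry. Its entries therefore lie in $[0,n]$, and so the constituent occurs in $\Lambda$. The first assertion now follows from Propositions \ref{minors} and \ref{onto}(ii).

For the second, apply Lemma \ref{split} to $K/Q\times\cB_\mu\times\{\mathrm{pt}\}$. It shows that $N_\mu$ is the sum, over the column lengths $k$ of $\mu$, of the spaces of sections vanishing on the preimage of $\cS_{[k]}$. Fix $k$ and let $\kappa=\mu-[k]$. Apply the lemma to $K/Q\times\cB_{[k]}\times\cB_\kappa$, with
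$$C=\cS_{[k]}\times\cB_\kappa,\qquad C'=K/Q\times\cB_\mu.$$
A section on $C'$ which vanishes on $C\cap C'$ extends to an element of $I(C)+I(C')$. It is thus the restriction of an element of $I(C)=N_{[k]}\otimes A_\kappa$. By Lemma \ref{ring}(iii), it is the top component of an element of $A_\kappa N_{[k]}\subset\mathcal J$.
\end{proof}

\subsection{}\label{park}
The next lemma is the step which is special to two colours.

\begin{lem}
Every point of $S_\mu$ lies in the closure of the $Q$--orbit of the point defined by some coloured matching.
\end{lem}

\begin{proof}
Every $Q$--orbit contains a torus--fixed point. So consider a matching $(i_l,j_l)_{l\le\ell}$ such that $(I_k,J_k)$ is admissible for each column length $k$ of $\mu$. For $l=1,2,\dots,\ell$ in turn, and for each colour, let $p_l^\pm$ be the first unused column of colour $\pm$ lying in the block of $i_l$ or to its right. Put $p_l^\pm=\infty$ if there is none.

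Fix a column length $k$ of $\mu$. For $b\in\{\lambda_1,\dots,\lambda_n\}$ set
$$O^\pm(b)=\{l\le k:\ i_l\le b<p_l^\pm\},\qquad h(b)=|I_k\cap[1,b]|-|J_k\cap[1,b]|.$$
If $(a,b]$ is a nonempty block, the construction gives
\begin{equation}\label{queue}
|O^\pm(b)|=\max\big\{0,\ |O^\pm(a)|+|I_k\cap(a,b]|-n^\pm(a,b)\big\}.
\end{equation}
Thus $|O^\pm(b)|$ is the maximum of $|I_k\cap(a,b]|-n^\pm(a,b)$ over all $a\le b$ in $\{\lambda_1,\dots,\lambda_n\}$. Admissibility says precisely that $|O^\pm(b)|\le h(b)$. Taking $k=\ell$ and $b=m$ shows that all the $p_l^\pm$ are finite.

We claim that the stronger inequality $|O^+(b)|+|O^-(b)|\le h(b)$ holds. This is clear if one of the two sets is empty. Otherwise \eqref{queue} and induction on $b$ give
$$|O^+(b)|+|O^-(b)|\le h(a)+2|I_k\cap(a,b]|-(b-a)\le h(b),$$
where the last step uses that $I_k$ and $J_k$ are disjoint.

Now $i'_l=\min(p_l^+,p_l^-)$ and $j'_l=\max(p_l^+,p_l^-)$ form a coloured matching. For all $k$ and $b$ as above we have $|I'_k\cap[1,b]|\le|I_k\cap[1,b]|$ and
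$$|J'_k\cap[1,b]|=|I_k\cap[1,b]|-|O^+(b)\cup O^-(b)|\ge|J_k\cap[1,b]|.$$
So each subspace of the given flag meets each $U_b$ in at least the same dimension as the corresponding subspace of the new flag. This is the usual criterion for lying in the closure of its $Q$--orbit.
\end{proof}

\subsection{}\label{lower}
We deduce the bound opposite to that of Proposition \ref{upper}.

\begin{prop}
The space $\operatorname{gr}\Gamma(I_Y)$ is contained in $\bigoplus_\mu N_\mu$.
\end{prop}

\begin{proof}
By $K$--equivariance it suffices to prove the following: if $g\in I_Y$ is homogeneous, and its components $g_\kappa\in A_\kappa$ vanish for all $\kappa$ lexicographically greater than $\mu$, then $g_\mu$ vanishes on $S_\mu$. The ideal $I_Y$ is $Q$--stable. So by Lemma \ref{park} we need only show that $g_\mu$ vanishes at the point of each coloured matching of length $\ell$.

Consider the linear form which sends a function of degree $|\mu|$ to the coefficient of $\prod a_l^{\mu_l}$ in its value at $\sum a_l\se_{i_lj_l}$. It kills $g$. Its weight is a permutation of $\tilde\mu$, so it kills $A_\kappa$ unless $\kappa$ dominates $\mu$. Hence it kills $g_\mu$. On $A_\mu$ it is a multiple of evaluation at the point in question, and the multiple is nonzero by Lemma \ref{ring}(ii).
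\end{proof}

\subsection{}
\emph{Proof of Theorem \ref{two}.} By Propositions \ref{upper} and \ref{lower}, the multiplicity of each irreducible $K$--module in $\cA/\mathcal J$ is at most its multiplicity in $\cA/\Gamma(I_Y)$. Since $\varphi$ is onto and kills $\Phi(\mathcal J)$, we get
$$\dim V(\bxi)\le\dim\Phi(\cA/\mathcal J)\le\dim\Phi(\cA/\Gamma(I_Y))=\dim\cM(A)/\cM(I_Y).$$
Lemma \ref{cone} now gives \eqref{goal}, and the proof is complete. \qed

\section{More than two factors}

\subsection{}
We first show that Theorem \ref{two} does not extend to three factors.

\begin{prop}
For $\lie{sl}_3$ and the weights $\omega_2$, $\omega_1+2\omega_2$, $2\omega_1$, the two sides of \eqref{star} are not isomorphic, even as $\lie g$--modules.
\end{prop}

\begin{proof}
Here $\xi^{\alpha_1}=\xi^{\alpha_2}=(2,1)$ and $\xi^{\alpha_1+\alpha_2}=(3,2,1)$. So $V(\bxi)$ is stable under the diagram automorphism, and hence is self--dual over $\lie g$. On the other hand $V(\omega_2)\otimes V(2\omega_1)=V(2\omega_1+\omega_2)\oplus V(\omega_1)$, and so the triple tensor product is
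$$\big(V(2\omega_1+\omega_2)\otimes V(\omega_1+2\omega_2)\big)\oplus V(2\omega_1+2\omega_2)\oplus V(\omega_1+\omega_2)\oplus V(3\omega_2).$$
The first three summands are self--dual and the last is not.
\end{proof}

The same example works for every $\lie{sl}_n$ with $n\ge3$, by restricting to the weights obtained from the top weight by subtracting $\alpha_1$ and $\alpha_2$. It persists if we add any number of factors $V(\omega_1+\omega_2)$, since characters form an integral domain.

\subsection{}
For $\lie g=\lie{sl}_4$, put
$$\mu_0=2\omega_1+4\omega_2+2\omega_3,\quad\mu_1=2\omega_1+\omega_2,\quad\mu_2=\omega_1+\omega_3,\quad\mu_3=\omega_2+2\omega_3.$$
The notation $V^{*j}$ indicates $j$ copies of $V$, placed at distinct points.

\begin{thm}\label{dep}
\textup{(i)} The isomorphism class of
$$V(\mu_0)^{*5}*V(\mu_1)^{z_1}*V(\mu_2)^{z_2}*V(\mu_3)^{z_3}$$
determines the ratio $(z_1-z_2)/(z_2-z_3)$.

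\textup{(ii)} The graded character of $V(\mu_0)^{*15}*V(\mu_1)^{*2}*V(\mu_2)^{*2}*V(\mu_3)^{*2}$ depends on the parameters.
\end{thm}

\begin{cor}
If the Dynkin diagram of $\lie g$ contains $A_3$, then fusion products of irreducible $\lie g$--modules depend on the parameters, and the fusion product is not associative.
\end{cor}

\begin{proof}
Consider the weights obtained from the top weight by subtracting simple roots of the subdiagram. The corresponding part of a fusion product is the fusion product for the subalgebra $\lie{sl}_4$, which gives the first claim. An iterated product of two graded modules at a time does not depend on the parameters, which gives the second.
\end{proof}

The proof of Theorem \ref{dep} occupies the next three subsections.

\subsection{}
Let $(\ell,e)=(1,2)$ in case (i), and $(\ell,e)=(2,3)$ in case (ii). Put $j=11\ell-4-e$, so that $j=5$ or $j=15$. Write the tensor product as $M_0\otimes M'$, with generator $v=v_0\otimes v'$. Here $M_0$ consists of the $j$ copies of $V(\mu_0)$, and $M'$ of the $3\ell$ other factors. Let $q_i(t)$ be the monic polynomial whose roots are the parameters of the copies of $V(\mu_i)$.

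The matrices $f_1=E_{31}$, $f_2=E_{32}$, $f_3=E_{42}$, $f_4=E_{41}$ commute. The coordinates of $\exp(\sum b_if_i)v_\mu$, for $\mu=\omega_1,\omega_2,\omega_3$, span the spaces
$$\langle1,b_1,b_4\rangle,\qquad\langle1,b_1,b_2,b_3,b_4,b_1b_3-b_2b_4\rangle,\qquad\langle1,b_3,b_4\rangle.$$
For a sum of fundamental weights they span the product of the corresponding spaces. Call $S\subset\{1,2,3,4\}$ \emph{forbidden} for $\mu_1$ if $S\supset\{2,3\}$, for $\mu_3$ if $S\supset\{1,2\}$, and for $\mu_2$ if $2\in S$ or $S\supset\{1,3,4\}$. Let $\mu\in\{\mu_1,\mu_2,\mu_3\}$. If $S$ is forbidden for $\mu$, the list shows that $\prod_{i\in S}f_i$ kills $v_\mu$. Otherwise the monomial $\prod_{i\in S}b_i$ lies in the span of the coordinates. This means that some linear form on $V(\mu)$ is nonzero on $\prod_{i\in S}f_i\,v_\mu$ and kills the images of $v_\mu$ under all other monomials in the $f_i$.

For a sequence $\mathbf c=(c_1,\dots,c_4)$ of factors of $M'$, let $w_{\mathbf c}$ be obtained from $v$ by applying each $f_i$ in the factor $c_i$. Their span $W$ does not depend on the parameters. By the previous paragraph, the nonzero $w_{\mathbf c}$ form a basis of $W$. Moreover, $W$ has a complement containing every vector obtained from $v$ by applying $f_1,f_1,f_3,f_3$, or $f_2,f_2,f_4,f_4$, in any factors of $M'$. Set
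$$w^{\mathbf s}=\prod_{i=1}^4(f_i\otimes q_0t^{s_i})\,v\in W,\qquad D=(q_1q_3)(t_2)\prod_{i\ne2}(q_1q_2q_3)(t_i).$$

\subsection{}\label{dual}
Let $\mathcal N$ be the space of polynomials $N(t_1,\dots,t_4)$, of total degree at most $e$ and of degree less than $2\ell$ in $t_2$, which vanish on the subspaces
\begin{equation}\label{lines}
\begin{gathered}
\{t_2=t_3=z\}\ \text{ for }q_1(z)=0,\qquad\{t_1=t_2=z\}\ \text{ for }q_3(z)=0,\\
\{t_1=t_3=t_4=z\}\ \text{ for }q_2(z)=0.
\end{gathered}
\end{equation}

\begin{lem}
The formula $\sum_{\mathbf s}\psi(w^{\mathbf s})\prod_it_i^{-s_i-1}=N/D$ defines an isomorphism $\psi\leftrightarrow N$ between the dual of $W/(W\cap F^{5j-1})$ and $\mathcal N$.
\end{lem}

\begin{proof}
We first show that $W\cap F^{5j-1}$ is spanned by the $w^{\mathbf s}$ with $\sum s_i<j$. These vectors clearly lie in it.

The vectors of $W$ have weight $\beta=2\alpha_1+4\alpha_2+2\alpha_3$ below the top weight. Down to this depth, $V(\mu_0)$ coincides with its Verma module. Let $y$ run over the ordered monomials in the $x_\alpha^-t^s$ with $s<j$. In this range of weights, the $yv_0$ therefore form a basis of $M_0$. By triangularity, $M_0\otimes M'$ is then the direct sum of the spaces $y(v_0\otimes M')$.

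Next, $F^{5j-1}$ is spanned by the vectors $yy'v$ with $\deg y+\deg y'<5j$, where $y'$ is a monomial in the $x_\alpha^-\otimes q_0t^s$. Each $y'v$ lies in $v_0\otimes M'$. Projecting onto the summand $y=1$, we see that $W\cap F^{5j-1}$ lies in the span of the $y'v$ with $y'$ of weight $-\beta$ and of degree less than $5j$.

Such a $y'$ has at most four factors, because each factor has degree at least $j$. Since $\alpha_2$ occurs at most once in any root, it has exactly four. Their root vectors are $f_1,f_2,f_3,f_4$, or $f_1,f_1,f_3,f_3$, or $f_2,f_2,f_4,f_4$. The last two types give vectors in the complement of $W$, and our assertion follows.

For any $\psi\in W^*$, the generating function in the statement equals
$$\sum_{\mathbf c}\psi(w_{\mathbf c})\prod_i\frac{q_0(z_{c_i})}{t_i-z_{c_i}},$$
where $z_c$ is the parameter of the factor $c$. By partial fractions, $W^*$ is thus identified with the space of quotients $N/D$ in which $N$ has smaller degree than $D$ in each variable and vanishes on the subspaces \eqref{lines}. Finally $\deg D=11\ell$, so $\psi$ kills all $w^{\mathbf s}$ with $\sum s_i<j$ if and only if $\deg N\le11\ell-4-j=e$.
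\end{proof}

\subsection{}
\emph{Proof of Theorem \ref{dep}.} (i) Let $N\in\mathcal N$. The coefficients of $t_4$ and $t_4^2$ in $N$ have degree at most one in $t_1,t_2,t_3$ and vanish on two skew lines, so they are zero. Hence $N$ is a quadric containing three pairwise skew lines of $\bc^3$. Such a quadric is unique up to a scalar, and so $\mathcal N$ is spanned by
$$(t_2-z_1)(t_3-z_2)(t_1-z_3)-(t_3-z_1)(t_1-z_2)(t_2-z_3).$$
The quadratic part of this polynomial is $(z_1-z_2)t_1t_2+(z_2-z_3)t_2t_3+(z_3-z_1)t_3t_1$. By Lemma \ref{dual}, the image of $W$ modulo $F^{24}$ is a line. The terms $t_1t_2$ and $t_2t_3$ give the values of $\psi$ on $w^{(1,0,2,2)}$ and $w^{(2,0,1,2)}$. In the fusion product we therefore have
$$(z_2-z_3)\,(f_1t^6)(f_2t^5)(f_3t^7)(f_4t^7)\bar v=(z_1-z_2)\,(f_1t^7)(f_2t^5)(f_3t^6)(f_4t^7)\bar v\ne0.$$
By Section \ref{fusion}, this proves (i).

(ii) Lemma \ref{dual} gives $\dim F^{74}=\dim(F^{74}+W)-\dim\mathcal N$. The first term on the right is lower semicontinuous in the parameters. It thus suffices to find distinct parameters at which $\dim\mathcal N$ exceeds its generic value.

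Let $N\in\mathcal N$, and restrict $N$ and its first derivatives to the diagonal $t_1=\cdots=t_4=t$. By \eqref{lines}, the restriction of $N$ is divisible by $q_1q_2q_3$, and that of $\partial_4N$ by $q_1q_3$. Since $\deg N\le3$, both are zero. For $i\le3$, the restriction of $\partial_iN$ is divisible by $q_i$, and so equals $c_iq_i$ for a constant $c_i$. Differentiating along the diagonal gives
$$c_1q_1+c_2q_2+c_3q_3=0.$$
Let $\mathcal N_0\subset\mathcal N$ be the subspace on which all the $c_i$ vanish. It is defined by linear equations depending polynomially on the parameters, so its dimension is upper semicontinuous. For generic parameters the $q_i$ are linearly independent, and $\mathcal N=\mathcal N_0$.

Now take $q_i=t^2-a_i$ with $(a_1,a_2,a_3)=(1,4,9)$, and let $(c_1,c_2,c_3)=(5,-8,3)$. Then $\sum c_i=\sum c_ia_i=0$. With $\{i,k,l\}=\{1,2,3\}$, put
$$N=\sum_{i=1}^3c_i\Big(\tfrac13t_i(t_k^2+t_l^2)-\tfrac13t_kt_l(t_k+t_l)-a_it_i\Big).$$
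On the plane $t_k=t_l=t$ this polynomial equals $c_i(t^2-a_i)(t_i-t)$. Hence it lies in $\mathcal N$ but not in $\mathcal N_0$, and $\dim\mathcal N$ exceeds its generic value. \qed

\subsection{}
We finish with a smaller example. Let $\lie g=\lie{so}_8$, with outer nodes $1,2,3$ and central node $4$.

\begin{thm}\label{dfour}
Two fusion products of the form
$$V(\omega_2+\omega_3)^{z_1}*V(\omega_1+\omega_3)^{z_2}*V(\omega_1+\omega_2)^{z_3}*V(\omega_4)^{z_4}$$
are isomorphic if and only if their parameters differ by an affine transformation of $\bc$.
\end{thm}

\begin{proof}
For $S\subset\{1,2,3\}$ let $f_S=\big(\prod_{i\in S}\ad x_i^-\big)x_4^-$. Let $S_i$ be the complement of $i$ in $\{1,2,3\}$, and put $m_i=(f_{\{i\}}t^2)(f_{S_i}t^3)\bar v$. By Section \ref{fusion}, it suffices to show that the linear relations among the $m_i$ are exactly the multiples of
\begin{equation}\label{d4rel}
\textstyle\sum_{i=1}^3(z_4-z_i)\,m_i=0.
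\end{equation}

Let $p=(t-z_1)(t-z_2)(t-z_3)$, and let $v'$ be the product of the first three highest weight vectors. Since $f_{\{i\}}$ kills the $i$--th of these, we have
$$(z_4-z_i)\Big(f_{\{i\}}\otimes\frac p{t-z_i}\Big)(f_{S_i}\otimes p)\,v=p(z_4)^2\,v'\otimes f_{\{i\}}f_{S_i}v_{\omega_4}.$$
Apply $x_1^-x_2^-x_3^-$ to the relation $(x_4^-)^2v_{\omega_4}=0$. This shows that $\sum_if_{\{i\}}f_{S_i}v_{\omega_4}$ is a linear combination of $x_4^-f_{\{1,2,3\}}v_{\omega_4}$ and $x_\theta^-v_{\omega_4}$, where $\theta$ is the highest root. The tensor products of $v'$ with these two vectors lie in $F^3$, and \eqref{d4rel} follows.

For the converse, let $\sum\kappa_i(z_4-z_i)=0$. We construct a linear form which kills $F^4$ and takes the value $\kappa_i$ on $m_i$. Write the elements of $\exp\lie n^-$ as
$$g=\exp(b\,x_\theta^-)\exp\Big(\sum_Sb_Sf_S\Big)\exp\Big(\sum_{i\le3}a_ix_i^-\Big).$$
Let $R_i$ be the derivative along right translation by $\exp(sx_i^-)$. Matrix coefficients identify $V(\mu)^*$ with the polynomial functions killed by all the $R_i^{\mu(h_i)+1}$. On functions independent of $b$ we have $R_i=\partial/\partial a_i$ for $i\le3$, and $R_4=\sum_S\big(\prod_{i\in S}a_i\big)\partial/\partial b_S$.

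Given $g_1,\dots,g_4$, let $\tilde a_i(t)$ be the polynomial of degree at most one with $\tilde a_i(z_c)=a_i(g_c)$ for $c\in S_i$. Put
$$B_S(c)=\sum_{T\subset S}(-1)^{|T|}\Big(\prod_{i\in T}\tilde a_i(z_c)\Big)b_{S\setminus T}(g_c),\qquad Z_S=\{4\}\cup\bigcup_{i\in S}S_i.$$
Let $\Psi_S$ be the divided difference of the values $B_S(c)$ at the points $z_c$, $c\in Z_S$. Define $\Psi=\sum_i\kappa_i\Psi_{\{i\}}\Psi_{S_i}$.

The function $\Psi$ has degree at most one in $a_i(g_c)$ for $c\in S_i$, and it does not involve the other $a_i(g_c)$. The operator $R_4$ in the variable $g_c$ sends $B_S(c)$ to $\prod_{i\in S}(a_i(g_c)-\tilde a_i(z_c))$, which is zero for $c\in Z_S\setminus\{4\}$. Hence $R_4$ kills $\Psi$ in the variables $g_1,g_2,g_3$. In the variable $g_4$ we get
$$R_4^2\Psi=\frac2{p(z_4)^2}\Big(\sum_i\kappa_i(z_4-z_i)\Big)\prod_{i\le3}\big(a_i(g_4)-\tilde a_i(z_4)\big)=0.$$
So $\Psi$ is a linear form on the tensor product.

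Now substitute $g_c=g(z_c)$, where $g(t)$ has polynomial coordinates, and give degree $s$ to the coefficient of $t^s$ in each coordinate. The coefficient of $t^s$ in $\tilde a_i(t)$ involves only terms of degree at least $s$. The same is then true of the polynomial in $t$ whose values are the $B_S(c)$. Hence $\Psi_S$ involves only terms of degree at least $|Z_S|-1$, and $\Psi$ only terms of degree at least $2+3=5$. This says that $\Psi$ kills $F^4$. Finally, for $g(t)=\exp(sf_{\{i\}}t^2)\exp(s'f_{S_i}t^3)$ the value of $\Psi$ is $\kappa_iss'$, and so $\Psi(m_i)=\kappa_i$.
\end{proof}

\end{document}
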